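\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}
\title{Stability of a propelled ball at large Reynolds numbers subject to the Navier boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rigid ball moves freely in a viscous incompressible fluid that occupies the rest of $\R^3$. The fluid slips on the ball according to the Navier condition, with or without friction, and the ball is propelled by the tangential stress that arises in thermocapillary migration. The potential flow past the ball is then an exact steady solution at every Reynolds number $Re$. We prove that this motion is nonlinearly asymptotically stable for all sufficiently large $Re$. No symmetry is imposed on the disturbance, and the basin of attraction contains an $H^1$-ball of radius $Re^{-12}$. For the linearized system we also find the relaxation law of the ball. Its axial velocity relaxes at Levich's rate $Re^{-1}$, while its transverse velocity relaxes at the faster rate $Re^{-3/4}$, with an explicit constant.

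\noindent
MSC: 35Q35, 35B35, 76D05

\noindent
Keywords: Fluid-structure interaction, Navier boundary condition, Stability, Large Reynolds number.
\end{abstract}

\section{Introduction}

We study the stability of a ball that travels fast through a viscous incompressible fluid. We use the frame that translates with the center of the ball, and put $\Omega=\{x\in\R^3;\,|x|>1\}$. The velocity $u$ and pressure $p$ of the fluid, and the translational and angular velocities $\eta$ and $\omega$ of the ball, satisfy
\begin{equation}\label{ns}
\pa_tu+(u-\eta)\cdot\nabla u=\ep\Delta u-\nabla p,\qquad \dv u=0\qquad\mbox{in }\Omega\times(0,\infty),
\end{equation}
\begin{equation}\label{bc}
\nu\cdot(u-\eta)=0,\qquad [(2\mathbb Du)\nu]_\tau+\alpha(u-\eta-\omega\times x)_\tau=h_*\qquad\mbox{on }\pa\Omega,
\end{equation}
\begin{equation}\label{newton}
m\frac{d\eta}{dt}+\int_{\pa\Omega}\mathbb S\nu\,d\sigma=0,\qquad
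J\frac{d\omega}{dt}+\int_{\pa\Omega}x\times\mathbb S\nu\,d\sigma=0,
\end{equation}
with $u\to0$ at infinity. Here $\nu=-x$ is the unit normal, $(\cdot)_\tau$ is the tangential part, $\mathbb Du$ is the symmetric gradient and $\mathbb S=2\ep\mathbb Du-p\mathbb I$. The friction coefficient $\alpha\ge0$, the mass $m\geq0$ and the moment of inertia $J>0$ are constants. The ball is driven by the thrust
\begin{equation}\label{thrust}
h_*=\tfrac32(2+\alpha)(e_3)_\tau,
\end{equation}
whose direction is fixed in space. For every $\ep>0$ there is the steady solution
\begin{equation}\label{steady}
\eta_s=-e_3,\quad\omega_s=0,\quad u_s=U-e_3,\qquad U=\nabla\Big(x_3+\frac{x_3}{2|x|^3}\Big),
\end{equation}
in which $U$ is the potential flow past the ball. The amplitude in \eqref{thrust} only fixes the unit of speed. Thus $1/\ep$ is the Reynolds number, and small $\ep$ means strong thrust.

For $\alpha=0$, \eqref{steady} is the solution of Young, Goldstein and Block \cite{YGB} for a spherical bubble in a temperature gradient, convection of heat being neglected. It is known to solve the full Navier-Stokes system, see Balasubramaniam and Chai \cite{BC}. For $\alpha>0$ it is the Navier-slip version of the flow around the neutral squirmer, for which we refer to the computations in \cite{CLLK}. Steady self-propelled motions under the Navier condition are constructed by Ne\v casov\'a, Roy and Silvestre \cite{NRS}.

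Deciding which motions of a body in a fluid are stable is a basic problem of the subject, see Galdi \cite{Ga02}. Under the no-slip condition, stability of the rest state was shown by Ervedoza, Maity and Tucsnak \cite{EMT} for a ball, and by Galdi \cite{Ga23} and Maity and Tucsnak \cite{MT} for other shapes. Under the Navier condition, Hishida and Jin \cite{HJ} have recently obtained decay estimates of the fluid-structure semigroup and deduced stability of the rest state of a ball. Their paper is our starting point. Nontrivial motions are treated by Silvestre \cite{Si} and Hishida \cite{H24} under smallness conditions, which amount to a small Reynolds number. Even if the translation of the body is prescribed, the stability theorems assume either smallness \cite{Sh} or a hypothesis on the spectrum \cite{Ne}. Stability at large Reynolds numbers is known for shear flows and flows close to them, see for instance \cite{BGM,GY}. We know of no such theorem for an impermeable body that translates in a three-dimensional fluid.

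The objective of this paper is to prove that \eqref{steady} is asymptotically stable for all small $\ep$, see Theorem \ref{main}. The form \eqref{thrust} of the thrust is essential, since it makes the basic flow irrotational. Towed or falling balls, which have a vortical wake, are not covered.

The energy method does not apply, because the strain $\nabla U$ is indefinite and of order one. Moreover, both poles of the ball are hyperbolic stagnation points, a classical source of instability in ideal fluids \cite{FV}. Our proof has three steps.

Firstly, we write the vortical part of the disturbance as the Helmholtz projection of a field $a$ that solves a parabolic system without pressure. This is the impulse variable of Kuz'min and Oseledets \cite{Os}, see also \cite{EL}. It can be estimated with weights that vary on the scale $\sqrt\ep$.

Secondly, we construct a weight that decreases along $U$ and makes this system dissipative. Near each pole it turns the equation into a harmonic oscillator, as in Witten's deformation \cite{Wi}; see \cite{DR} for the relation to transport by gradient flows. Witten's weight itself would cost a factor $e^{C/\ep}$. Ours costs only $\ep^{-5/16}$. This loss is compensated by the weakness of the boundary layer under the Navier condition, familiar from the inviscid limit \cite{IS}. The idea of flushing vorticity by a potential flow is also used in control theory \cite{CMS}.

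Thirdly, we have to control the ball. Viscosity damps its velocity only at the rate $\ep$ found by Levich \cite{Le}. A transverse displacement, however, produces vorticity that exerts a larger force, of order $\ep^{3/4}$, and stability depends on the sign of this force. We compute it from an explicit approximate solution of the adjoint system. That solution is related to Moore's boundary layer \cite{Mo} and to the draping of a magnetic field over a sphere \cite{DP}. The force turns out to be restoring, see Theorem \ref{lin}.

Section \ref{res} states the results. Sections \ref{pre}, \ref{led} and \ref{force} carry out the three steps. The linear and nonlinear theorems are proved in sections \ref{prlin} and \ref{prmain}.

\section{Results}\label{res}

\subsection{Fluid-structure operator}

We use spherical coordinates $(r,\theta,\varphi)$ with $x_3=r\cos\theta$, and write
\[
\begin{gathered}
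\hat x=x/r,\qquad y=r-1,\qquad \bar y=\min\{y,1\},\qquad \la x_3\ra=(1+x_3^2)^{1/2},\\
\lambda(r)=1-r^{-3},\qquad k(r)=1+\tfrac12r^{-3},\qquad \Omega_2=\{1<r<2\}.
\end{gathered}
\]
The norm and inner product of $L^2(\Omega)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. Those of $L^2(\pa\Omega)$ carry the subscript $\pa$. The subscripts $T$ and $\pa,T$ indicate that the $L^2$-norm over $0<t<T$ is taken as well. The constants $c,C>0$, and those in $\lesssim$ and $O(\cdot)$, may depend on $\alpha,m,J$ but not on $\ep$ or $T$. Let $P$ be the orthogonal projection onto the space $L^2_\sigma(\Omega)$ of solenoidal fields with vanishing normal trace.

For $e\in\R^3$ set $K_e=\nabla(k(r)\,e\cdot x)$. This field is harmonic and solenoidal, it equals $\frac32e_\tau$ on $\pa\Omega$, and $e-K_e$ is a gradient of order $r^{-3}$. Integration gives
\begin{equation}\label{K}
\|e-K_e\|^2=\tfrac{2\pi}3|e|^2,\qquad \|K_e\|_\pa^2=6\pi|e|^2,\qquad \la K_e,d\times x\ra_\pa=0\quad(d\in\R^3).
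\end{equation}

The underlying spaces are
\[
\begin{split}
X&=\{W=(v,\xi,\omega)\in L^2(\Omega)^3\times\R^3\times\R^3;\ \dv v=0,\ \nu\cdot(v-\xi)|_{\pa\Omega}=0\},\\
V&=\{W\in X;\ v\in H^1(\Omega)^3\}.
\end{split}
\]
If $\alpha=0$, the torque vanishes. Then $\omega$ is constant, as in \cite[subsection 2.2]{HJ}, and does not enter the other equations. \emph{In that case we always drop $\omega$ from $W$.} Every $W\in X$ has the orthogonal decomposition
\begin{equation}\label{dec}
v=w+(\xi-K_\xi),\qquad w=Pv.
\end{equation}
With $M=m+2\pi/3$, the energy norm is therefore
\begin{equation}\label{norm}
\|W\|_X^2=\|v\|^2+m|\xi|^2+J|\omega|^2=\|w\|^2+M|\xi|^2+J|\omega|^2.
\end{equation}
For $W$ and $\Psi=(\psi,e,d)$ in $V$, put
\[
\fa(W,\Psi)=2\la\mathbb Dv,\mathbb D\psi\ra+\alpha\la v-\xi-\omega\times x,\psi-e-d\times x\ra_\pa,
\]
$\fa(W)=\fa(W,W)$ and $\|W\|_V^2=\|W\|_X^2+\fa(W)$. By Lemma \ref{korn} below, $\fa(W)$ is equivalent to $\|\nabla v\|^2+|\xi|^2+|\omega|^2$.

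The fluid-structure operator $A$ is the self-adjoint operator in $X$ associated with $\fa$. We use the elliptic estimate
\begin{equation}\label{ell}
\|v\|_{H^2(\Omega)}\lesssim\|AW\|_X+\|W\|_X,\qquad W\in D(A),
\end{equation}
which is due to Jin, see \cite[subsection 2.1]{HJ}. It is stated there for a homogeneous body. The values of $m\ge0$ and $J>0$ are immaterial, since the norms \eqref{norm} are all equivalent.

\subsection{Steady motion and equation for the disturbance}

We have
\begin{equation}\label{U}
U=K_{e_3}=\lambda\cos\theta\,\hat x-k\sin\theta\,e_\theta,\qquad U_3=\lambda+\tfrac32r^{-3}\sin^2\theta .
\end{equation}
Thus $U_3>0$ except at the poles $\pm e_3$. The matrix $\nabla U=O(r^{-4})$ is symmetric, and
\begin{equation}\label{strain}
\nabla U(\pm e_3)=\pm\,\mathrm{diag}\,(-\tfrac32,-\tfrac32,3).
\end{equation}

Any field $z$ tangent to the unit sphere satisfies $[(2\mathbb Dz)\nu]_\tau=\rot z\times\nu+2z$ there. Hence \eqref{steady} fulfills \eqref{bc}. It solves \eqref{ns} with $p_s=(1-|U|^2)/2$. The force vanishes because $p_s$ is even and $\mathbb DU=O(r^{-4})$ is divergence free. The torque vanishes by \eqref{K}.

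Put $u=u_s+v$ and $\eta=\eta_s+\xi$. Multiplying \eqref{ns} by $\psi$ and using \eqref{bc}--\eqref{newton}, we obtain
\begin{equation}\label{evo}
\frac{dW}{dt}+\ep AW+BW=N(W),\qquad W(0)=W_0,
\end{equation}
where
\[
(BW,\Psi)_X=\la U\cdot\nabla v+(v-\xi)\cdot\nabla U,\psi\ra,\qquad (N(W),\Psi)_X=-\la(v-\xi)\cdot\nabla v,\psi\ra .
\]
Since $v-\xi$ is tangent to $\pa\Omega$, we have $(N(W),\Psi)_X=\la G,\nabla\psi\ra=\int_\Omega G_{ij}\pa_j\psi_i\,dx$ for $\Psi\in V$, with $G=v\otimes(v-\xi)$. We are thus led to the linear problem
\begin{equation}\label{weak}
\frac d{dt}(W,\Psi)_X+\ep\fa(W,\Psi)+(BW,\Psi)_X=\la G,\nabla\psi\ra\quad(\Psi\in V),\qquad W(0)=W_0.
\end{equation}
For $W_0\in X$ and $G\in L^2(0,T;L^2(\Omega))$, Lions' theorem provides a unique solution in $L^2(0,T;V)\cap H^1(0,T;V^*)$.

\subsection{Main theorems}

Set
\[
c_*=3\cdot2^{-7/4}\sqrt\pi\,\Gamma(\tfrac14)\int_{-1}^1\frac{(1+s)^{3/2}}{(2+s)^{1/4}}\,ds,
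\]
\[
\gamma_1=\gamma_2=(2+\alpha)c_*\ep^{3/4},\qquad\gamma_3=6\pi(2+\alpha)\ep .
\]

\begin{theorem}\label{lin}
Let $\alpha\ge0$, $m\ge0$ and $J>0$. There are $\ep_0>0$ and $C>0$ such that the following holds for $0<\ep\le\ep_0$.
\begin{enumerate}
\item For all $T>0$, $W_0\in X$ and $G\in L^2(0,T;L^2(\Omega))$, the solution of \eqref{weak} satisfies
\begin{equation}\label{linest}
\sup_{0\le t\le T}\|W(t)\|_X+\Big(\int_0^T\fa(W)\,dt\Big)^{1/2}\le C\ep^{-4}\big(\|W_0\|_X+\|G\|_T\big).
\end{equation}
\item Let $G=0$ and $W_0=(\xi_0-K_{\xi_0},\xi_0,0)$ with $\xi_0\in\R^3$. Then
\begin{equation}\label{relax}
\sup_{t\ge0}\big|\xi_j(t)-e^{-\gamma_jt/M}\xi_{0,j}\big|\le C\ep^{1/16}|\xi_0|,\qquad j=1,2,3.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The data in the second item describe an impulse given to the ball. For $\alpha=0$ the number $\gamma_3=12\pi\ep$ is Levich's drag coefficient. The transverse coefficient is larger by a factor of order $Re^{1/4}$.
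\end{remark}

The principal result is the nonlinear stability of \eqref{steady}.

\begin{theorem}\label{main}
Let $\alpha\ge0$, $m\ge0$ and $J>0$. There is $\ep_1>0$ with the following property. If $0<\ep\le\ep_1$ and $W_0\in V$ satisfies $\|W_0\|_V\le\ep^{12}$, then \eqref{evo} has a unique global strong solution
\[
W\in C([0,\infty);V)\cap L^2_{\rm loc}([0,\infty);D(A))\cap H^1_{\rm loc}([0,\infty);X).
\]
It satisfies
\begin{equation}\label{stable}
\sup_{t\ge0}\|W(t)\|_V+\Big(\int_0^\infty\fa(W)\,dt\Big)^{1/2}\le\ep^{-6}\|W_0\|_V
\end{equation}
and
\begin{equation}\label{conv}
\lim_{t\to\infty}\big(\|u(t)-u_s\|_{H^1(\Omega)}+|\eta(t)-\eta_s|\big)=0 .
\end{equation}
If $\alpha>0$, then $\omega(t)\to0$ as well. If $\alpha=0$, the angular velocity keeps its initial value, which may be arbitrary.
\end{theorem}

\begin{remark}
The exponent $12$ is not claimed to be optimal. The number $\ep_1$ depends on $\alpha$, so that the no-slip condition is not included.
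\end{remark}

\section{Preparatory results}\label{pre}

Let $Y=\{a\in H^1(\Omega)^3;\ \nu\cdot a|_{\pa\Omega}=0\}$. Its elements need not be solenoidal. We often use the trace inequality
\begin{equation}\label{trace}
\|z\|_\pa^2\lesssim\|z\|_{L^2(\Omega_2)}\|z\|_{H^1(\Omega_2)}.
\end{equation}

\begin{lemma}\label{korn}
For $a\in Y$ and $W\in V$ we have
\begin{gather}
\|\nabla a\|^2-\|a\|_\pa^2=\|\rot a\|^2+\|\dv a\|^2,\label{id1}\\
2\|\mathbb Dv\|^2=\|\nabla v\|^2+\|v-\xi\|_\pa^2=\|\rot v\|^2+2\|v-\xi\|_\pa^2.\label{id2}
\end{gather}
Moreover, $\fa(W)$ is equivalent to $\|\nabla v\|^2+|\xi|^2+|\omega|^2$.
\end{lemma}

\begin{proof}
Integrate the identity $\pa_ia_j\pa_ja_i-(\dv a)^2=\dv(a\cdot\nabla a-a\dv a)$, and note that $\nu\cdot(a\cdot\nabla a)=|a|^2$ on $\pa\Omega$ for tangent fields. This gives \eqref{id1}. The same computation for $v-\xi$ gives \eqref{id2}; there is no contribution from infinity since $v\in H^1$. The last assertion follows from $\|v\|_\pa\lesssim\|v\|_{L^6}+\|\nabla v\|\lesssim\|\nabla v\|$.
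\end{proof}

\begin{lemma}\label{proj}
If $a\in Y$, then $Pa\in Y$, $\rot Pa=\rot a$ and
\[
\|Pa\|_\pa^2\lesssim\|\la x_3\ra^{-1}a\|\,\big(\|\nabla a\|+\|\la x_3\ra^{-1}a\|\big).
\]
\end{lemma}

\begin{proof}
The first two assertions follow from the $H^2$-regularity for the Neumann problem. Let $h\in L^2(\Omega)^3$ vanish for $r>2$. In that region $Ph$ is the gradient of a harmonic function, is square integrable, and has no flux through spheres. Expansion in spherical harmonics gives $|Ph|\lesssim r^{-3}\|h\|$ for $r\ge3$, so that $\|rPh\|\lesssim\|h\|$. By duality,
\[
\|Pa\|_{L^2(\Omega_2)}\lesssim\|\la x_3\ra^{-1}a\|.
\]
Also $\|\nabla Pa\|^2=\|\rot a\|^2+\|Pa\|_\pa^2$ by \eqref{id1}. We insert both relations into \eqref{trace} and absorb the boundary term.
\end{proof}

We now remove the pressure. Write $[U,z]=U\cdot\nabla z-z\cdot\nabla U$. Given a solution of \eqref{weak}, decomposed as in \eqref{dec}, set
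\begin{equation}\label{g}
g=(2+\alpha)(K_\xi-w)+\alpha\,\omega\times x\qquad\mbox{on }\pa\Omega .
\end{equation}
By Lions' theorem there is a unique $a\in L^2(0,T;Y)\cap H^1(0,T;Y^*)$ with $a(0)=w(0)$ and
\begin{equation}\label{a}
\begin{split}
\frac d{dt}\la a,\psi\ra+\la U\cdot\nabla a+a\cdot\nabla U,\psi\ra&+\ep\la\nabla a,\nabla\psi\ra-\ep\la a,\psi\ra_\pa\\
&=\ep\la g,\psi\ra_\pa+\la G,\nabla\psi\ra\qquad(\psi\in Y).
\end{split}
\end{equation}

\begin{proposition}\label{red}
We have $w=Pa$. Furthermore, for every $e\in\R^3$,
\begin{gather}
M\xi'\cdot e+\la a,[U,K_e]\ra+\ep\la g,K_e\ra_\pa=-\la G,\nabla K_e\ra,\label{xi}\\
J\omega'+\frac{8\pi}3\alpha\ep\,\omega=\alpha\ep\int_{\pa\Omega}x\times w\,d\sigma.\label{om}
\end{gather}
\end{proposition}

\begin{proof}
Polarization of \eqref{id2} gives
\[
\fa(W,\Psi)=\la\rot w,\rot\psi\ra-\la g,\psi-e\ra_\pa-\alpha\la w-K_\xi-\omega\times x,d\times x\ra_\pa .
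\]
Since $\rot U=0$, we also have
\begin{equation}\label{lie}
U\cdot\nabla z+z\cdot\nabla U=\rot z\times U+\nabla(U\cdot z).
\end{equation}
Take $\Psi=(\psi,0,0)$ with $\psi\in Y\cap L^2_\sigma(\Omega)$ in \eqref{weak}. The result is
\[
\frac d{dt}\la w,\psi\ra+\la\rot w\times U,\psi\ra+\ep\la\rot w,\rot\psi\ra=\ep\la g,\psi\ra_\pa+\la G,\nabla\psi\ra .
\]
By \eqref{a}, \eqref{id1} and \eqref{lie}, $Pa$ satisfies the same equation with the same $g$. The difference $z=w-Pa$ obeys $\frac d{dt}\|z\|^2\le C\ep^{-1}\|z\|^2$ and $z(0)=0$. Hence $z=0$.

The choice $\Psi=(0,0,d)$ gives \eqref{om}. Finally, take $\Psi=(e-K_e,e,0)$. Then $(W,\Psi)_X=M\xi\cdot e$ and $\fa(W,\Psi)=\la g,K_e\ra_\pa$. Since $v-\xi=w-K_\xi$,
\[
(BW,\Psi)_X=\la U\cdot\nabla w+w\cdot\nabla U,e-K_e\ra-\int_{\pa\Omega}(U\cdot K_\xi)(e\cdot\nu)\,d\sigma .
\]
The last integrand is odd. The first term equals
\[
\la w,[U,K_e]+\nabla(U\cdot e)\ra=\la w,[U,K_e]\ra.
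\]
The bracket of two solenoidal tangent fields is solenoidal and tangent. Thus $[U,K_e]=O(r^{-4})$ belongs to $L^2_\sigma(\Omega)$, and $w$ may be replaced by $a$. This proves \eqref{xi}.
\end{proof}

\section{Local energy decay}\label{led}

\subsection{Construction of the weight}

Let $L\ge6$ and $0<\kappa\le2$. Define $\ell_\kappa$ on $[0,\infty)$ by
\[
\ell_\kappa(0)=0,\qquad \ell_\kappa'(s)=s/2\quad(s\le L),\qquad \ell_\kappa'(s)=\kappa/s\quad(s>L),
\]
and set $V_\kappa=s\ell_\kappa'-(\ell_\kappa')^2$. Then $0\le s\ell_\kappa'\le2V_\kappa$. For fixed $L$ we have $\ell_\kappa(s)=\kappa\log(1+s)+O(1)$.

\begin{lemma}\label{osc}
There is an absolute constant $C$ such that
\[
\int\big(|\nabla h|^2+V_\kappa(|s|)h^2\big)\,ds\ge\big(\min\{\kappa,\beta\}-CL^{-2}\big)\int h^2\,ds ,
\]
where $\beta=\frac12$ for $h\in H^1(0,\infty)$, $\beta=\frac32$ for $h\in H^1_0(0,\infty)$, and $\beta=1$ for $h\in H^1(\R^2)$.
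\end{lemma}

\begin{proof}
In each case $\beta$ is the lowest eigenvalue of $-\Delta+|s|^2/4$. Choose $j_1^2+j_2^2=1$ with $j_1=1$ for $|s|\le L/2$, $j_1=0$ for $|s|\ge L$, and $|\nabla j_i|\le C/L$. We use the localization formula
\begin{equation}\label{ims}
|\nabla h|^2=\sum_i|\nabla(j_ih)|^2-\sum_i|\nabla j_i|^2h^2.
\end{equation}
For $|s|\le L$ we have $V_\kappa=|s|^2/4$, so the eigenvalue bound applies to $j_1h$. For $|s|\geq L/2$ we have $V_\kappa\ge\kappa-4L^{-2}$, which takes care of $j_2h$.
\end{proof}

Let $\chi(s)=\min\{1,\max\{2s,0\}\}$ and put
\[
\begin{split}
\mu_-&=\ell_2\big(\sqrt{3/\ep}\;\bar y\big),\\
\mu_+&=-\ell_{1/2}\big(\sqrt{3/\ep}\;\bar y\big)+\chi(1-y)\,\ell_{1/8}\big(\sqrt{3/(2\ep)}\,\sin\theta\big)-\ell_{1/8}\big(\sqrt{3/(2\ep)}\big),\\
\mu_0&=\chi(-x_3)\mu_-+\chi(x_3)\mu_+,\qquad \mu=\mu_0-\Lambda\arctan x_3 .
\end{split}
\]
The constants $L$ and $\Lambda$ will be fixed independently of $\ep$. Note that $\mu_+\le0\le\mu_-$, and that both functions are constant for $r\ge2$. The definitions give
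\begin{gather}
|\nabla\mu|\lesssim\ep^{-1/2}\la x_3\ra^{-1},\qquad e^\mu\lesssim\ep^{-1}\ \mbox{ in }\Omega,\qquad e^\mu\lesssim1\ \mbox{ on }\pa\Omega,\label{mu1}\\
e^{-\mu}\lesssim\ep^{-5/16}(\sqrt\ep+\bar y)^{1/2}\ \mbox{ in }\Omega,\qquad e^{-\mu}\lesssim1\ \mbox{ for }x_3\le0 .\label{mu2}
\end{gather}
For $z\in Y$ set $\tn z^2=\ep\|\nabla z\|^2+\|\la x_3\ra^{-1}z\|^2$ and
\[
Q(z)=\int_\Omega\big(\ep|\nabla z|^2+\mathcal V|z|^2+z\cdot(\nabla U)z\big)\,dx,\qquad\mathcal V=-U\cdot\nabla\mu-\ep|\nabla\mu|^2 .
\]

\begin{proposition}\label{coer}
One can choose $L$ and $\Lambda$ so that $Q(z)\ge c\tn z^2$ for all $z\in Y$ and all small $\ep$.
\end{proposition}

\begin{proof}
By \eqref{U}, $x_3$ does not decrease along $U$. In $\{x_3\le0\}$ the function $y$ does not increase. In $\{x_3\ge0\}$ the function $y$ does not decrease and $\sin\theta$ does not increase. In view of the signs of $\mu_\pm$, we get $U\cdot\nabla\mu_0\le0$. Also $\ep|\nabla\mu_0|^2\le C_L\la x_3\ra^{-2}$. Therefore
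\begin{equation}\label{away}
\mathcal V-|\nabla U|\ge(\Lambda U_3-C_L'-2\ep\Lambda^2)\la x_3\ra^{-2},
\end{equation}
where $C_L$ and $C_L'$ depend only on $L$.

Suppose now that $z$ is supported within distance $\delta\le1/4$ of a pole $\pm e_3$. There $\mu_0=\mu_\pm$, and
\[
\mathcal V\ge-U\cdot\nabla\mu_\pm-\ep|\nabla\mu_\pm|^2-o(1)
\]
as $\ep\to0$, with $L$ and $\Lambda$ fixed. We use the coordinates $(\hat x_1,\hat x_2,y)$, in which the metric is Euclidean up to a factor $1+O(\delta)$. Put $s_1=\sqrt{3/\ep}\,y$ and $s_2=\sqrt{3/(2\ep)}\,|(\hat x_1,\hat x_2)|$. Then
\[
U\cdot\nabla s_1=\pm3(1+O(\delta))s_1,\qquad U\cdot\nabla s_2=\mp\tfrac32(1+O(\delta))s_2 .
\]
Moreover $\ep|\nabla s_1|^2=3$, $\ep|\nabla s_2|^2\le\frac32$ and $\nabla s_1\cdot\nabla s_2=0$. In the next two paragraphs $C$ is absolute.

Near the rear pole $e_3$ we obtain
\[
\mathcal V\ge(1-C\delta)\big(3V_{1/2}(s_1)+\tfrac32V_{1/8}(s_2)\big)-o(1).
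\]
We apply Lemma \ref{osc} to each component of $z$, once in $y$ and once in $(\hat x_1,\hat x_2)$. Together with \eqref{strain} this yields
\[
Q(z)\ge\big(3\cdot\tfrac12+\tfrac32\cdot\tfrac18-\tfrac32-C\delta-CL^{-2}-o(1)\big)\|z\|^2 .
\]

Near the front pole $-e_3$ we have $\mathcal V\ge3(1-C\delta)V_2(s_1)-o(1)$. Write $z=z_r\hat x+z_\tau$ with $z_r=z\cdot\hat x$. Then $|\nabla z|^2\ge|\pa_rz_r|^2+|\pa_rz_\tau|^2$, and $z_r=0$ on $\pa\Omega$. Lemma \ref{osc} in the variable $y$ gives
\[
Q(z)\ge\big(3\cdot\tfrac32-3\big)\|z_r\|^2+\big(3\cdot\tfrac12+\tfrac32\big)\|z_\tau\|^2-\big(C\delta+CL^{-2}+o(1)\big)\|z\|^2 .
\]

We fix $L$ and $\delta$ so that $Q(z)\ge(\frac17-o(1))\|z\|^2$ in both cases. At distance at least $\delta/2$ from the poles, $U_3$ has a positive lower bound. We fix $\Lambda$ so that the right-hand side of \eqref{away} exceeds $\la x_3\ra^{-2}$ there for small $\ep$. We combine the three regions by \eqref{ims}, at the cost $C\ep\delta^{-2}\|z\|_{L^2(\Omega_2)}^2$. For small $\ep$ this gives
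\[
Q(z)\ge\tfrac18\|\la x_3\ra^{-1}z\|^2\qquad(z\in Y).
\]
By \eqref{away} we also have $Q(z)\ge\ep\|\nabla z\|^2-C\|\la x_3\ra^{-1}z\|^2$. The two bounds imply the assertion.
\end{proof}

\subsection{Weighted estimates}

A second weight records that the field produced at the boundary stays close to $\pa\Omega$ and to the rear axis. Put
\[
f=\frac{\min\{1,f_0\}}{1+\max\{x_3,0\}},\qquad f_0=r^2\lambda(r)(1-\cos\theta).
\]
Then
\begin{equation}\label{f}
f|_{\pa\Omega}=0,\qquad U\cdot\nabla f\le0,\qquad|\nabla f|\lesssim\la x_3\ra^{-1},\qquad \bar y\,\theta^2/r\lesssim f\le1 .
\end{equation}
Indeed, $(1+\cos\theta)f_0=r^2\lambda\sin^2\theta$ is constant along $U$, and $\cos\theta$ does not decrease along $U$. On $\{f_0\le1,\ r\ge2\}$ we have $x_3>0$ and $\theta\lesssim1/r$, so that $\nabla f_0$ is bounded there.

For $a\in Y$ define
\[
\cE(a)=\tn{e^\mu a}+\ep^{-1/2}\tn{fe^\mu a}.
\]
From \eqref{mu1}, \eqref{mu2}, \eqref{trace} and Lemma \ref{proj} we get
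\begin{gather}
\ep^{1/2}\|e^\mu\nabla a\|+\ep^{1/4}\|e^\mu a\|_\pa\lesssim\tn{e^\mu a}\le\cE(a),\label{E1}\\
\|\la x_3\ra^{-1}a\|+\ep^{1/2}\|\nabla a\|+\ep^{1/4}\|Pa\|_\pa\lesssim\ep^{-5/16}\cE(a).\label{E2}
\end{gather}

\begin{proposition}\label{wei}
Let $a$ solve \eqref{a}, and set
\[
S=\|g\|_{\pa,T}+\ep^{-3}\big(\|w(0)\|+\|G\|_T\big).
\]
For small $\ep$ we have
\begin{equation}\label{west}
\sup_{t\le T}\|e^\mu a(t)\|+\|\cE(a)\|_T\lesssim\ep^{3/4}S,\qquad\|w\|_{\pa,T}\lesssim\ep^{3/16}S .
\end{equation}
\end{proposition}

\begin{proof}
Let $\varrho$ be a bounded Lipschitz function and $z=\varrho a$. The choice $\psi=\varrho^2a$ in \eqref{a} gives
\[
\begin{split}
\frac12\frac d{dt}\|z\|^2+\int_\Omega\Big(\ep|\nabla z|^2&-\big(\varrho\,U\cdot\nabla\varrho+\ep|\nabla\varrho|^2\big)|a|^2+z\cdot(\nabla U)z\Big)dx\\
&=\ep\|z\|_\pa^2+\ep\la\varrho g,z\ra_\pa+\la G,\nabla(\varrho z)\ra .
\end{split}
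\]
For $\varrho=e^\mu$ and for $\varrho=fe^\mu$, \eqref{mu1} and \eqref{f} show that $\|\nabla(\varrho z)\|\lesssim\ep^{-3/2}\tn z$ and $\|z(0)\|\lesssim\ep^{-1}\|w(0)\|$.

Take first $\varrho=e^\mu$. The integral is then $Q(z)$. By \eqref{E1} and \eqref{mu1}, the boundary terms are at most $C\ep^{1/2}\tn z^2+C\ep^{3/4}\|g\|_\pa\tn z$. Proposition \ref{coer} yields
\[
\frac d{dt}\|e^\mu a\|^2+c\tn{e^\mu a}^2\lesssim\ep^{3/2}\|g\|_\pa^2+\ep^{-3}\|G\|^2 .
\]

Take next $\varrho=fe^\mu$. The boundary terms vanish. Since $U\cdot\nabla f\le0$, the integral is at least
\[
Q(z)-\ep\int_\Omega\big(2|\nabla f||\nabla\mu||z||e^\mu a|+|\nabla f|^2|e^\mu a|^2\big)\,dx .
\]
The subtracted term is at most $C\ep^{1/2}\tn z\tn{e^\mu a}+C\ep\tn{e^\mu a}^2$. Hence
\[
\frac d{dt}\|fe^\mu a\|^2+c\tn{fe^\mu a}^2\lesssim\ep\tn{e^\mu a}^2+\ep^{-3}\|G\|^2 .
\]
Integration in time gives the first estimate in \eqref{west}. The second follows from \eqref{E2}, because $\frac34-\frac5{16}-\frac14=\frac3{16}$.
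\end{proof}

\section{Transverse force on the ball}\label{force}

The term $\la a,[U,K_e]\ra$ in \eqref{xi} vanishes for $e=e_3$. For $e=e_1$ it is the leading force. We evaluate it by testing \eqref{a} with the field $b$ of the following proposition. In this section $K=K_{e_1}$.

\begin{proposition}\label{corr}
For small $\ep$ there is $b\in Y$ such that
\begin{gather}
\|b\|+\|b\|_\pa\lesssim\ep^{-1/4},\qquad\|\nabla b\|\lesssim\ep^{-3/4},\qquad\|\la x_3\ra e^{-\mu}b\|\lesssim\ep^{-5/16},\label{b1}\\
\la K_\xi,K+b\ra_\pa=c_*\ep^{-1/4}\xi_1+O(|\xi|)\qquad(\xi\in\R^3),\label{b2}
\end{gather}
and such that $\mathcal R(a)=\la a,[U,K+b]\ra-\ep\la\nabla a,\nabla b\ra+\ep\la a,b\ra_\pa$ satisfies
\begin{equation}\label{b3}
|\mathcal R(a)|\lesssim\ep^{1/8}\cE(a)\qquad(a\in Y).
\end{equation}
\end{proposition}

\begin{proof}
\emph{1. Ingredients.} Consider the unit field
\[
E=\cos\varphi\,e_\theta-\sin\varphi\,e_\varphi=e_1-\frac{\hat x_1(\hat x+e_3)}{1+\hat x_3}.
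\]
It is tangent to the spheres, smooth for $\theta<\pi$, and equal to $e_1$ for $\theta=0$. As derivations,
\[
U=\lambda\cos\theta\,\pa_r-\frac kr\sin\theta\,\pa_\theta,\qquad E=\frac1r\Big(\cos\varphi\,\pa_\theta-\frac{\sin\varphi}{\sin\theta}\,\pa_\varphi\Big).
\]
Since $(k-\lambda)/r=\lambda'/2$, we find for every scalar function $h$ that
\begin{equation}\label{br}
[U,hE]=\Big(U\cdot\nabla h+\frac{\lambda'}2h\cos\theta\Big)E+\frac{\lambda h}r\,\hat x_1\hat x .
\end{equation}
The coefficient of $E$ vanishes for $h=\lambda^{-1/2}$. We remove the singularity of this function at $\pa\Omega$ by means of
\[
H(\lambda,\tau)=(4\pi\tau)^{-1/2}\int_\R|\lambda-s|^{-1/2}e^{-s^2/4\tau}\,ds .
\]
Scaling and the usual properties of the heat kernel give, for $\lambda\ge0$,
\begin{equation}\label{H}
\begin{gathered}
H_\tau=H_{\lambda\lambda},\qquad\lambda H_\lambda+2\tau H_\tau=-\tfrac12H,\qquad|\pa_\lambda^jH|\lesssim(\lambda+\sqrt\tau)^{-1/2-j},\\
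H_\lambda(0,\tau)=0,\qquad H(0,\tau)=\frac{\Gamma(1/4)}{\sqrt{2\pi}}\,\tau^{-1/4},\qquad|H-\lambda^{-1/2}|\lesssim\tau\lambda^{-5/2}.
\end{gathered}
\end{equation}
From now on $H$ is evaluated at $\lambda=\lambda(r)$ and $\tau=\ep q(\theta)$, where
\[
q=\frac{2(2+\cos\theta)}{(1+\cos\theta)^2}\ge\frac32,\qquad q'=\frac{2\sin\theta\,(3+\cos\theta)}{(1+\cos\theta)^3}.
\]
This function solves
\begin{equation}\label{q}
\tfrac32q'\sin\theta+6q\cos\theta=9 .
\end{equation}
If $\nabla_S$ denotes the angular part of the gradient, then
\begin{equation}\label{qb}
q'\sin\theta\lesssim q,\qquad q'/q+|\nabla_SE|\lesssim q^{1/4}.
\end{equation}

\emph{2. Definition of $b$.} Fix smooth cut-off functions $\zeta_1(r)$ and $\zeta_2(\theta)$. They equal $1$ for $r\le2$ and $\theta\le\pi/4$, and vanish for $r\ge3$ and $\theta\ge\pi/2$, respectively. Put
\[
b=b_1+b_0,\qquad b_1=\zeta_1HE,\qquad b_0=\zeta_2\big((1-\zeta_1)\lambda^{-1/2}-k\big)E .
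\]
The field $b_0$ is smooth and independent of $\ep$, and $|\nabla^jb_0|\lesssim r^{-3-j}$. On the support of $b_1$ the quantities $\lambda$, $y$ and $\bar y$ are comparable. By \eqref{H} and \eqref{qb},
\[
|b_1|+|\nabla_Sb_1|\lesssim q^{1/4}(\lambda+\sqrt{\ep q})^{-1/2}\le\ep^{-1/4},\qquad|\pa_rb_1|\lesssim\ep^{-3/4}.
\]
Thus $b_1$ extends by zero to $\theta=\pi$ as a Lipschitz field, and $b\in Y$. Since $q\le4$ for $x_3\ge0$, \eqref{mu2} implies
\begin{equation}\label{bw}
e^{-\mu}\big(|b_1|+|\nabla_Sb_1|\big)\lesssim\ep^{-5/16}.
\end{equation}
This proves \eqref{b1}. Because $\int_0^{2\pi}E\,d\varphi=\pi(1+\cos\theta)e_1$, we have
\[
\la K_\xi,b_1\ra_\pa=\frac{3\pi}2\,\xi_1\int_0^\pi H(0,\ep q)(1+\cos\theta)\sin\theta\,d\theta=c_*\ep^{-1/4}\xi_1 ,
\]
which gives \eqref{b2}.

\emph{3. Viscous terms.} By \eqref{E1}, \eqref{mu2} and \eqref{bw},
\[
\ep|\la\nabla a,\nabla b_0\ra|+\ep|\la\nabla_Sa,\nabla_Sb_1\ra|+\ep|\la a,b\ra_\pa|\lesssim\ep^{3/16}\cE(a).
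\]
Since $\pa_rb_1=0$ on $\pa\Omega$, the remaining viscous term is
\[
-\ep\la\pa_ra,\pa_rb_1\ra=\ep\big\la a,\pa_r^2b_1+\tfrac2r\pa_rb_1\big\ra .
\]
Let $D=\ep(\sqrt\ep+y)^{-3/2}$ for $r\le3$, and $D=0$ otherwise. By \eqref{H},
\[
\ep\big(\pa_r^2b_1+\tfrac2r\pa_rb_1\big)=\ep\zeta_1(\lambda')^2H_\tau E+O(D).
\]
Moreover, \eqref{mu2} shows that
\begin{equation}\label{D}
\int_\Omega D|a|\,dx\lesssim\ep^{11/16}\Big(\int_0^2\frac{dy}{(\sqrt\ep+y)^2}\Big)^{1/2}\cE(a)\lesssim\ep^{7/16}\cE(a).
\end{equation}
Hence $\mathcal R(a)=\la a,R\ra+O(\ep^{3/16}\cE(a))$, where $R=[U,K+b]+\ep\zeta_1(\lambda')^2H_\tau E$.

\emph{4. Cancellation.} We claim that
\begin{equation}\label{R}
|R|\lesssim\theta r^{-4}+D .
\end{equation}
By \eqref{br} and the homogeneity relation in \eqref{H}, $R=R_1+R_2$ with
\[
\begin{split}
R_1&=[U,K+b_0]+(U\cdot\nabla\zeta_1)HE+\zeta_1\frac{\lambda H}r\,\hat x_1\hat x,\\
R_2&=\ep\zeta_1H_\tau\Big\{(\lambda')^2-2\lambda'q\cos\theta-\frac kr\,q'\sin\theta\Big\}E .
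\end{split}
\]
The expression in braces vanishes at $r=1$ by \eqref{q}, so it is $O(yq)$ by \eqref{qb}. Thus $|R_2|\lesssim y\tau(y+\sqrt\tau)^{-5/2}$ for $r\le3$. This is $O(D)$ for $\theta\le\pi/2$, and $O(1)$ for all $\theta$. So $R_2$ satisfies \eqref{R}.

We have $|R_1|\lesssim r^{-4}$ everywhere, which suffices for $\theta\ge\pi/4$. For $\theta\le\pi/4$ we write $K+b_0=(K-kE)+(1-\zeta_1)\lambda^{-1/2}E$ and use \eqref{br} again:
\[
R_1=[U,K-kE]+(U\cdot\nabla\zeta_1)(H-\lambda^{-1/2})E+\frac\lambda r\big(\zeta_1H+(1-\zeta_1)\lambda^{-1/2}\big)\hat x_1\hat x .
\]
The smooth field $K-kE$ vanishes on the axis $\theta=0$, and $U$ is tangent to this axis. Their bracket therefore vanishes there too. It follows that $|R_1|\lesssim\theta+\ep$ for $r\le3$. For $r\ge3$, the field $R_1=[U,K+b_0]$ vanishes on the axis and has gradient $O(r^{-5})$. This completes the proof of \eqref{R}.

\emph{5. Conclusion.} By the Schwarz inequality,
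\[
\int_\Omega\theta r^{-4}|a|\,dx\lesssim\Theta\,\|\la x_3\ra^{-1}(\sqrt\ep+f)e^\mu a\|\le\sqrt\ep\,\Theta\,\cE(a),\qquad
\Theta=\Big\|\frac{\theta r^{-3}e^{-\mu}}{\sqrt\ep+f}\Big\| .
\]
From \eqref{mu2} and \eqref{f} we infer
\[
\Theta^2\lesssim\ep^{-5/8}\int_1^\infty\frac{\sqrt\ep+\bar y}{r^2}\int_0^\pi\frac{\theta^3\,d\theta}{(\sqrt\ep+\bar y\theta^2)^2}\,dr .
\]
The inner integral is $O\big((\sqrt\ep+\bar y)^{-2}|\log\ep|\big)$, so that $\Theta\lesssim\ep^{-5/16}|\log\ep|$. Together with \eqref{D} and \eqref{R}, this gives $|\mathcal R(a)|\lesssim\ep^{3/16}|\log\ep|\,\cE(a)$, and \eqref{b3} follows.
\end{proof}

\section{Proof of Theorem \ref{lin}}\label{prlin}

Let $T<\infty$, so that the quantity $S$ of Proposition \ref{wei} is finite. By \eqref{g}, \eqref{K} and \eqref{west},
\begin{equation}\label{gS}
\|\xi\|_T+\|\omega\|_T\lesssim S,\qquad\|g\|_{\pa,T}\lesssim\|\xi\|_T+\|\omega\|_T+\ep^{3/16}S .
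\end{equation}
We derive a damped equation for each velocity component of the ball. Recall that $\|G\|_T\le\ep^3S$. From \eqref{om}, and from \eqref{xi} with $e=e_3$, we get
\begin{equation}\label{ode1}
J\omega'+\tfrac{8\pi}3\alpha\ep\,\omega=\rho_0,\qquad M\xi_3'+\gamma_3\xi_3=\rho_3,\qquad\|\rho_0\|_T+\|\rho_3\|_T\lesssim\ep^{19/16}S .
\end{equation}

Next, $\la U\cdot\nabla a+a\cdot\nabla U,b\ra=-\la a,[U,b]\ra$. We subtract \eqref{a} with $\psi=b$ from \eqref{xi} with $e=e_1$. For $\tilde\xi_1=\xi_1-\la a,b\ra/M$ this yields
\[
M\tilde\xi_1'+\ep\la g,K_{e_1}+b\ra_\pa+\mathcal R(a)=-\la G,\nabla(K_{e_1}+b)\ra .
\]
By \eqref{g}, \eqref{b1} and \eqref{b2},
\[
\big|\ep\la g,K_{e_1}+b\ra_\pa-\gamma_1\xi_1\big|\lesssim\ep|\xi|+\ep^{3/4}\big(\|w\|_\pa+|\omega|\big).
\]
We define $\tilde\xi_2$ in the same way, after rotating $b$ through $\pi/2$ about the $x_3$-axis. Propositions \ref{wei} and \ref{corr} then give, for $j=1,2$,
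\begin{gather}
\sup_{t\le T}|\xi_j-\tilde\xi_j|+\|\xi_j-\tilde\xi_j\|_T\lesssim\ep^{7/16}S,\label{mod}\\
M\tilde\xi_j'+\gamma_j\tilde\xi_j=\rho_j,\qquad\|\rho_j\|_T\lesssim\ep^{7/8}S+\ep^{3/4}\|\omega\|_T .\label{ode2}
\end{gather}
Also $|\tilde\xi_j(0)-\xi_j(0)|\lesssim\ep^{-1/4}\|w(0)\|\le\ep^{11/4}S$.

A solution of $h'+\gamma h=\rho$ with $\gamma>0$ satisfies
\begin{equation}\label{elem}
\|h\|_T\le\gamma^{-1/2}|h(0)|+\gamma^{-1}\|\rho\|_T,\qquad\sup_{t\le T}|h(t)-e^{-\gamma t}h(0)|\le\gamma^{-1/2}\|\rho\|_T .
\end{equation}
We apply the first bound to \eqref{ode1} and then to \eqref{ode2}. Setting
\[
I=\ep^{-3/8}\big(|\xi_1(0)|+|\xi_2(0)|\big)+\ep^{-1/2}\big(|\xi_3(0)|+|\omega(0)|\big),
\]
we obtain $\|\xi\|_T+\|\omega\|_T\lesssim I+\ep^{1/8}S$. By \eqref{gS} the same bound holds for $\|g\|_{\pa,T}$. For small $\ep$ the term $\ep^{1/8}S$ is absorbed, and
\begin{equation}\label{S}
S\lesssim I+\ep^{-3}\big(\|w(0)\|+\|G\|_T\big).
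\end{equation}

\emph{1.} By \eqref{mu2} and \eqref{west} we have $\|w(t)\|\le\|a(t)\|\lesssim\ep^{7/16}S$. The second bound in \eqref{elem} and \eqref{mod} give $|\xi(t)|+|\omega(t)|\lesssim\|W_0\|_X+S$. From \eqref{id2} and $\rot v=\rot a$ we get
\[
\fa(W)\lesssim\|\nabla a\|^2+\|w\|_\pa^2+|\xi|^2+|\omega|^2 .
\]
Hence $\int_0^T\fa(W)\,dt\lesssim\ep^{-1/8}S^2$ by \eqref{E2}, \eqref{west} and \eqref{gS}. Now \eqref{linest} follows from \eqref{S}.

\emph{2.} Here $a(0)=w(0)=0$, $\omega(0)=0$ and $G=0$. By linearity it suffices to treat two cases.

If $\xi_0$ is parallel to $e_3$, the solution is axisymmetric by uniqueness, so that $\xi_1=\xi_2=0$. We have $S\lesssim\ep^{-1/2}|\xi_0|$. By \eqref{ode1} and \eqref{elem}, the error in \eqref{relax} is $O(\ep^{11/16}S)=O(\ep^{3/16}|\xi_0|)$.

If $\xi_0$ is orthogonal to $e_3$, then $S\lesssim\ep^{-3/8}|\xi_0|$ and $\|\omega\|_T\lesssim\ep^{3/16}S$. By \eqref{ode1}--\eqref{elem}, the error is $O(\ep^{7/16}S)=O(\ep^{1/16}|\xi_0|)$.

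All bounds are independent of $T$, so the theorem is proved. \hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{prmain}

\emph{1. Local solutions.} Since $\nabla U\in L^2\cap L^3$, we have $\|BW\|_X\lesssim\fa(W)^{1/2}$. The H\"older and Sobolev inequalities together with \eqref{ell} give
\begin{equation}\label{bil}
\begin{split}
\|(v-\xi)\cdot\nabla\tilde v\|\lesssim{}&\fa(W)^{1/2}\fa(\tilde W)^{1/2}\\
&+\fa(W)^{1/2}\fa(\tilde W)^{1/4}\big(\|A\tilde W\|_X+\|\tilde W\|_X\big)^{1/2}
\end{split}
\end{equation}
for $W\in V$ and $\tilde W\in D(A)$. The nonnegative self-adjoint operator $A$ has maximal $L^2$-regularity with trace space $V$. The usual contraction argument therefore provides a unique local strong solution. It can be continued as long as $\|W\|_V$ stays bounded.

\emph{2. Stability.} Put
\[
\mathcal N(T)=\sup_{t\le T}\|W(t)\|_V+\Big(\int_0^T\fa(W)\,dt\Big)^{1/2},
\]
and suppose that $\mathcal N(T)\le1$. We multiply \eqref{evo} by $AW$ and use \eqref{bil} with the Young inequality to obtain
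\begin{equation}\label{H1}
\frac d{dt}\fa(W)\le C\ep^{-3}\fa(W).
\end{equation}
The function $W$ solves \eqref{weak} with $G=v\otimes(v-\xi)$, and
\[
\|G\|\le\|v\|_{L^4}^2+|\xi|\|v\|\lesssim\|v\|^{1/2}\|\nabla v\|^{3/2}+|\xi|\|v\|\lesssim\|W\|_V\,\fa(W)^{1/2}.
\]
Thus $\|G\|_T\lesssim\mathcal N(T)^2$. We integrate \eqref{H1} and apply \eqref{linest}. The result is
\[
\mathcal N(T)\le C_1\ep^{-11/2}\big(\|W_0\|_V+\mathcal N(T)^2\big).
\]
Choose $\ep_1\le\min\{\ep_0,\frac12\}$ with $C_1\ep_1^{1/2}\le\frac14$. Then $\mathcal N(T)\le2\ep^6$ implies
\[
\mathcal N(T)\le\ep^{-6}\|W_0\|_V\le\ep^6.
\]
Since $\mathcal N$ is continuous and $\mathcal N(0)\le\ep^{12}$, the solution is global and satisfies \eqref{stable}.

\emph{3. Convergence.} In this step $\ep$ is fixed. The function $\fa(W)$ is integrable over $(0,\infty)$ and satisfies \eqref{H1}, so it tends to zero. By Lemma \ref{korn},
\[
\|\nabla v(t)\|+|\xi(t)|+|\omega(t)|\to0 .
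\]
It remains to show that $\|W(t)\|_X\to0$. In the energy relation
\[
\frac12\frac d{dt}\|W\|_X^2+\ep\fa(W)=-\la(v-\xi)\cdot\nabla U,v\ra
\]
the right-hand side is $O(\fa(W))$, because $\nabla U\in L^{6/5}\cap L^{3/2}$. Hence $\|W(t)\|_X$ has a limit. In view of \eqref{norm} and $w=Pa$, it suffices to prove that $\liminf_{t\to\infty}\|a(t)\|=0$.

By \eqref{E2}, \eqref{west} and \eqref{S}, both $\|\nabla a\|$ and $\|\la x_3\ra^{-1}a\|$ belong to $L^2(0,\infty)$. So does $\|G\|$. Recall that $U-e_3=O(r^{-3})$, $\nabla U=O(r^{-4})$ and $L^{6/5}(\R^3)\subset\dot H^{-1}(\R^3)$. Thus \eqref{a} shows that $\tilde a=(1-\zeta_1)a$ satisfies
\[
\pa_t\tilde a+\pa_3\tilde a-\ep\Delta\tilde a=F\ \mbox{ in }\R^3\times(0,\infty),\qquad F\in L^2(0,\infty;\dot H^{-1}(\R^3)).
\]
For $t>s$ the energy estimate of the Duhamel term gives
\[
\|\tilde a(t)\|_{L^2}\le\|e^{\ep(t-s)\Delta}\tilde a(s)\|_{L^2}+\ep^{-1/2}\|F\|_{L^2(s,\infty;\dot H^{-1})}.
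\]
Letting $t\to\infty$ and then $s\to\infty$, we find $\|\tilde a(t)\|_{L^2}\to0$. Finally, $\|\zeta_1a\|$ belongs to $L^2(0,\infty)$, so it tends to zero along a sequence of times. This proves \eqref{conv}. \hfill$\Box$

\end{document}
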